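\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Haus}{\dim_{\mathrm{H}}}
\newcommand{\ubox}{\overline{\dim}_{\mathrm{B}}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sm}[1]{\langle #1\rangle}
\DeclareMathOperator{\sat}{sat}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Missing digits points on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K\subset\R^n$ be a missing digits set and let $M$ be a suitably curved analytic manifold of any codimension. We show that if $\Haus K+\dim M>n$, then $M$ contains many points whose expansions eventually obey the digit restrictions. Nothing is assumed about the base or the digits. For curves, such points have Hausdorff dimension exactly $\max\{0,\Haus K+1-n\}$.

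These results come from a criterion for an individual projection of a self-similar measure to have a H\"older continuous density. In the plane, the criterion holds outside a zero-dimensional set of directions. Its proof rests on a new entropy inequality, which compares the digits of the points in one prescribed slice with independent digits.
\end{abstract}

\maketitle

\section{Introduction}

Suppose that we forbid some digits in the coordinates of a point and also ask the point to lie on a manifold $M$. If these demands were independent, they could be met once the dimension of the missing digits set exceeds the codimension of $M$. Yu \cite{Y} showed that they can be met when the set is very large in a Fourier analytic sense. We reach the whole predicted range. Three special cases come first, and the general statements are in Section \ref{sec:results}.

\begin{thmx}\label{A}
Fix a decimal digit and an integer $k\geq 2$. For all large $l$, the set of $t\in[0,1]$ such that none of $t,t^2,\dots,t^k$ uses this digit after the $l$th decimal place has Hausdorff dimension
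\[
\max\{0,\,1-k\log_{10}(10/9)\}.
\]
This is positive exactly when $k\leq 21$.
\end{thmx}

\begin{rem*}
The corresponding example in \cite{Y} has $k=3$ and base $10^{9000}$. Its upper box dimension is shown there to lie in $[1/30,7/10]$, and is predicted to be $7/10$. Theorem \ref{curves} supplies the lower bound which confirms this.
\end{rem*}

\begin{thmx}\label{B}
Let $K\subset\R^2$ be a self-similar set generated by homotheties, with $\Haus K>1$. Then $\{x+ty:(x,y)\in K\}$ contains an interval for all $t$ outside a closed set of Hausdorff dimension zero. If $K$ is a missing digits set, then for all $t$ outside a set of Hausdorff dimension zero, the image of its natural measure has a H\"older continuous density.
\end{thmx}

\begin{thmx}\label{C}
Let $n\geq2$ and let $K\subset\R^n$ be a missing digits set with $\Haus K>n-1$. The radial projection of $K$ from any point of $\R^n$ has non-empty interior in the sphere.
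\end{thmx}

\begin{rem*}
For $n=2$ the proof also applies to pinned distances and to $(x,y)\mapsto xy$. In particular, $K\cdot K$ contains an interval if $K\subset\R$ is a missing digits set with $\Haus K>1/2$. This is \cite[Conjecture 1.1]{Y}.
\end{rem*}

\subsection{Solving equations with missing digits}
The hypothesis in \cite{Y} is that the Fourier $l^1$-dimension of $K$ exceeds $n-\sigma(M)$, where $\sigma(M)\leq\frac12\dim M$ is the Fourier decay exponent of $M$. For the curve $(t,\dots,t^k)$ this requires each coordinate set to have dimension above $1-1/k^2$, while independence suggests $1-1/k$. Moreover, the $l^1$-dimension can be much smaller than the Hausdorff dimension. The problem left open is the following.

\begin{ques}
Does $\Haus K+\dim M>n$ force $M$ to contain missing digits points? Do they form a set of dimension $\Haus K+\dim M-n$?
\end{ques}

\subsection{From typical slices to prescribed slices}
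After magnification, $M$ is close to a fibre of a linear map $\pi:\R^n\to\R^m$. Fourier analysis and $L^q$ estimates describe most fibres of $\pi$. We need a prescribed fibre, and repeated magnification might keep it among the exceptional ones.

To exclude this, we choose a random word among those whose cylinders lie along the given fibre. Its digits are dependent. We show, however, that every additive function of them retains as much entropy as it has for independent digits, apart from the cost of the conditioning (Theorem \ref{compare}). So the cylinders are spread evenly across the fibre, at a scale exponentially smaller than their own size. The argument involves no averaging over $\pi$. This matters for curves, whose tangent lines form only a one-parameter family.

\section{Results in this paper}\label{sec:results}

Throughout, $1\leq m<n$.

\subsection{Homogeneous sets and missing digits sets}
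Let $0<\lambda<1$ and let $D\subset\R^n$ be finite and non-empty. For $w\in D^k$ put $z_w=\sum_{i=1}^k\lambda^iw_i$. We always assume that for some $c_0>0$ and all $k$,
\begin{equation}\label{sep}
|z_w-z_{w'}|\geq c_0\lambda^k\qquad(w\neq w'\in D^k).
\end{equation}
Let $V_1,V_2,\dots$ be independent and uniform on $D$, and let $\mu$ be the law of $\sum_i\lambda^iV_i$. We call its support $K$ a \emph{homogeneous set}. Its Hausdorff dimension is
\[
s=\log\#D/\log(1/\lambda).
\]
If $\lambda=1/p$ for an integer $p\geq2$ and $D\subset\{0,\dots,p-1\}^n$, then $K$ is a \emph{missing digits set}. A manifold can lie in a hole of $K$, so we follow \cite{Y} and leave the first $l$ digits free:
\[
K_{p,D,l}=p^{-l}(\Z^n+K).
\]

\subsection{Twisted manifolds}
A connected analytic submanifold $M\subset\R^n$ of codimension $m$ is \emph{twisted} if for each $m$-dimensional linear subspace $R$ there is $z\in M$ with $T_zM\cap R=\{0\}$. A curve is twisted if and only if it lies in no affine hyperplane. By the constant rank theorem, connected manifolds which are strongly non-degenerate in the sense of \cite{Y} are twisted.

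In higher dimensions it is not enough to avoid hyperplanes. Let $M\subset\R^2\times\R^3$ be the product of the circle $x^2+y^2=3$ and a sphere, and let $D=\{0\}^2\times\{0,\dots,p-1\}^3$. Then $s=3>m=2$. But $M$ misses every $K_{p,D,l}$, since the circle has no rational points.

\subsection{Admissible maps}
Given a linear map $\pi:\R^n\to\R^m$, let $\nu=\pi\mu$ and let $\nu_k$ be the law of $\sum_{i\leq k}\lambda^i\pi V_i$. Let $\Delta_k$ consist of the standard basis vectors and the differences $z_w-z_{w'}$ with $w,w'\in D^k$.

\begin{defn}
For $C\geq1$ and $0<\sigma<1$, let $\cA(C,\sigma)$ be the compact set of $\pi$ with $\|\pi\|\leq C$ such that, for all $k\geq1$,
\begin{align}
|\det(\pi v_1,\dots,\pi v_m)|&\geq\lambda^{Ck}|v_1\wedge\dots\wedge v_m| &&(v_1,\dots,v_m\in\Delta_k),\tag{A1}\label{A1}\\
|\hat\nu_k(\xi)|&\leq C|\xi|^{-\sigma} &&(1\leq|\xi|\leq\lambda^{-(1+\sigma)k}).\tag{A2}\label{A2}
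\end{align}
A map is \emph{admissible} if it belongs to some $\cA(C,\sigma)$.
\end{defn}

The exponent $\sigma$ can be arbitrarily small.

\subsection{Results}

\begin{thm}[Manifolds]\label{manifolds}
Let $M$ be twisted of codimension $m$, let $K$ be a missing digits set of dimension $s>m$, and let $\epsilon>0$.
\begin{enumerate}
\item For every non-empty open $M'\subset M$ and all large $l$,
\[
\Haus(M'\cap K_{p,D,l})\geq s-m-\epsilon.
\]
\item Almost every point of $M$ has a neighbourhood $M'\subset M$ such that $\ubox(M'\cap K_{p,D,l})\leq s-m+\epsilon$ for all $l$.
\end{enumerate}
\end{thm}

\begin{thm}[Curves]\label{curves}
Let $M\subset\R^n$ be a connected analytic curve contained in no affine hyperplane, and let $K$ be any missing digits set. For all large $l$,
\[
\Haus(M\cap K_{p,D,l})=\max\{0,\Haus K+1-n\}.
\]
\end{thm}

Both theorems rest on a uniform local limit theorem. For a function $f$ on $\R^m$, write $f_k(x)=\lambda^{-mk}f(\lambda^{-k}x)$.

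\begin{thm}[Densities]\label{density}
Let $K$ be a homogeneous set with $s>m$. For each admissible $\pi$, the measure $\pi\mu$ has a H\"older continuous density $g_\pi$. Moreover, if $f\in C_c^\infty(\R^m)$ and $\int f=1$, then $\|\nu_k*f_k-g_\pi\|_\infty\to0$ exponentially fast, uniformly for $\pi\in\cA(C,\sigma)$.
\end{thm}

It follows that $\pi\mapsto g_\pi$ is continuous on $\cA(C,\sigma)$ in the supremum norm.

\subsection{Admissible maps are abundant}
A \emph{frame} is an $n\times m$ matrix with orthonormal columns.

\begin{thm}\label{abundant}
Let $K$ be a homogeneous set with $s>m$ and let $\alpha>0$. There are $\sigma>0$, frames $\mathbf v_1,\mathbf v_2,\dots$ and numbers $r_i>0$ with $\sum_i r_i^\alpha<\infty$, which have the following property. For every $c>0$ there is $C$ such that
\[
\|\pi\|\leq1/c\ \text{ and }\ |\det\pi\mathbf v_i|\geq cr_i\ \text{ for all }i\quad\Longrightarrow\quad\pi\in\cA(C,\sigma).
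\]
\end{thm}

Suppose that $\Theta$ is a measure on a bounded set of linear maps, and that for some $\alpha>0$,
\begin{equation}\label{nonconc}
\Theta\{\pi:|\det\pi\mathbf v|\leq r\}\ll r^\alpha\quad\text{uniformly in the frame }\mathbf v.
\end{equation}
Letting $c\to0$ in Theorem \ref{abundant}, we see that $\Theta$-almost every $\pi$ is admissible.

\section{Other related works}

For general sets, the classical Fourier argument gives interior in almost every projection to $\R^m$ when the dimension exceeds $2m$, see \cite{Mat}. For planar self-similar sets of dimension above one, Shmerkin and Solomyak \cite{SS} obtained positive length outside a zero-dimensional set of directions. Shmerkin \cite{Sh} determined $L^q$ dimensions on the line and deduced $L^q$ densities for finite $q$. Corso and Shmerkin \cite{CS} extended the dimension theorem to $\R^d$.

More recent results on individual parameters include \cite{ARW} and \cite{JS}, which use rotations, and \cite{CFMZ}, which places rational Bernoulli convolutions in $L^q$ for all finite $q$. Banaji and Yu \cite{BY} showed that $K\cdot K$ has positive length for self-similar $K\subset\R$ of dimension above $0.765\ldots$. Radial projections of certain products of missing digits sets are studied in \cite{Y2}. Irrationality alone cannot replace admissibility in Theorem \ref{density}, by examples of Simon and Vag\'o \cite{SV}.

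The new ingredient here is Theorem \ref{compare}. The other steps adapt known ideas.
\begin{itemize}
\item Proposition \ref{slices} follows from \cite{Sh} when $m=1$. Our proof for general $m$ follows the strategy of \cite{H,Sh,CS}, with a stationary process in the manner of Furstenberg \cite{Fu}.
\item Splitting the digits, so as to combine full dimension with Fourier decay, comes from \cite{Sh14,SS}.
\item Theorem \ref{abundant} uses the Erd\H{o}s--Kahane argument, see \cite{PSS}.
\item Proposition \ref{stable} is a version of the recurrent compact set criterion of Moreira and Yoccoz \cite{MY}.
\end{itemize}

\section{Preliminaries}

\subsection{Entropy}
Logarithms are now to base $1/\lambda$, so $\log\#D=s$. We write $H$, $h$ and $I$ for Shannon entropy, differential entropy and mutual information. For a sequence $W$, put $W_{a,b}=(W_i)_{a<i\leq b}$.

The \emph{cubes of level $k$} are the dyadic cubes whose side lies in $[\lambda^k,2\lambda^k)$. Let $[X]_k$ be the one containing $X$, and let $H_k(X)=H([X]_k)$. The same notation is used for measures. We use the following facts freely:
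\begin{itemize}
\item if $|X-X'|\ll\lambda^k$, then $H([X]_k\mid[X']_k)=O(1)$;
\item $H_{j+k}(x+\lambda^jX)=H_k(X)+O(1)$ for constant $x$;
\item $H_k(\omega*\theta)\geq H_k(\omega)-O(1)$.
\end{itemize}
We also need Marton's coupling inequality \cite{Mar}. It says that a random word in $D^N$ of entropy $sN-d$ can be coupled with a uniform word so that the expected number of differing letters is $O(\sqrt{dN})$.

\subsection{Adding noise}
Let $G$ be uniform on a cube of side $\lambda^k$ in $\R^m$. All other variables in this subsection take finitely many values and are jointly independent of $G$. Then
\begin{equation}\label{hH}
h(G+X)=H_k(X)-mk+O(1).
\end{equation}
Let $Z=G+X$. Conditioning on $Y$ gives, whatever the dependence between $X$ and $Y$,
\begin{equation}\label{lip}
|h(Z+Y)-h(Z)|\leq H(Y).
\end{equation}
If $Y$ is independent of $Z$, we put
\[
\partial(Y\mid Z)=h(Z+Y)-h(Z)=I(Y;Z+Y)\in[0,H(Y)].
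\]
For independent $Y,Y',Z$ we have
\begin{equation}\label{submod}
\partial(Y\mid Z)-\partial(Y\mid Z+Y')=\partial(Y'\mid Z)-\partial(Y'\mid Z+Y)\geq0.
\end{equation}
The identity is immediate. The inequality is data processing, and goes back to Kaimanovich and Vershik \cite{KV}.

\subsection{Hochman's inverse theorem}
Let $\mathsf H(\omega,i)$ be the base $2$ entropy of $\omega$ with respect to dyadic cubes of side $2^{-i}$. A random $i$-component of $\omega$ is obtained by choosing such a cube according to its mass, conditioning on it, and rescaling to the unit cube.

\begin{thm}[{\cite[Theorem 2.8]{H}}]\label{hochman}
For $\eta,R>0$ and a large integer $r'$, there is $\delta>0$ such that the following holds for all large $k'$. Suppose that $\omega,\theta$ are probability measures on $[-R,R]^d$ with $\mathsf H(\omega*\theta,k')<\mathsf H(\omega,k')+\delta k'$. Then there are subspaces $\Pi_0,\dots,\Pi_{k'}$ such that, for uniformly random $0\leq i\leq k'$ and random $i$-components $\omega',\theta'$, with probability above $1-\eta$:
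\begin{itemize}
\item $\theta'$ gives mass at least $1-\eta$ to the $\eta$-neighbourhood of a translate of $\Pi_i$;
\item $\mathsf H(\omega',r')\geq\mathsf H(P\omega',r')+(\dim\Pi_i-\eta)r'$, where $P$ is the orthogonal projection to $\Pi_i^\perp$.
\end{itemize}
\end{thm}

By a \emph{projection} $\R^d\to\R^{d'}$ we mean a linear map $\rho$ with $\rho\rho^{T}=\mathrm{Id}$. If $U\in\R^d$ has law $\omega$, put
\[
\sat_{j,r}(\omega)=\sup_{\rho}H\big([U]_{j+r}\mid[U]_j,[\rho U]_{j+r}\big),
\]
where $\rho$ runs over the projections $\R^d\to\R^{d-1}$.

\begin{lem}\label{growth}
For $0<c<1$ and $R>0$ there is $\epsilon>0$ with the following property. For each large $r$ there is $\delta>0$ such that, for all large $k$, the conditions
\[
H_k(\theta)\geq ck,\qquad\#\{0\leq j<k:\sat_{j,r}(\omega)>(1-c)r\}\leq\epsilon k
\]
on probability measures $\omega,\theta$ on $[-R,R]^d$ imply $H_k(\omega*\theta)\geq H_k(\omega)+\delta k$.
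\end{lem}

\begin{proof}
Take $\eta$ small in terms of $c$, and let $r',k'$ be the dyadic generations of levels $r,k$. If the conclusion fails, Theorem \ref{hochman} applies. Call $i$ good if its two assertions hold with probability at least $1-\sqrt\eta$ given $i$. At most $\sqrt\eta(k'+1)$ indices are not good. With $b=\lfloor\log_2(1/\eta)\rfloor$, telescoping gives
\[
\sum_{i\leq k'}\big(\mathsf H(\theta,i+b)-\mathsf H(\theta,i)\big)\geq bck'-O(b^2).
\]
Each term is at most $db$, and is $O(1)$ if $i$ is good and $\Pi_i=\{0\}$. So at least $ck'/(2d)$ good indices have $\Pi_i\neq\{0\}$.

For such an $i$, let $\rho$ be a projection whose kernel is a line in $\Pi_i$. We always have $\mathsf H(\rho\omega',r')\leq\mathsf H(P\omega',r')+(\dim\Pi_i-1)r'+O(1)$. Hence, for the $j$ with $\lambda^j$ closest to $2^{-i}$,
\[
\sat_{j,r}(\omega)\geq(1-\sqrt\eta)(1-\eta)r-O(1)>(1-c)r.
\]
This happens for $\gg ck$ values of $j$, which is a contradiction if $\epsilon$ is small.
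\end{proof}

\subsection{Fourier transforms}
For a probability measure $\omega$ on $\R^m$, $r>0$ and $\xi_0\in\R^m$,
\begin{equation}\label{planch}
r^m\int_{|\xi-\xi_0|\leq1/r}|\hat\omega(\xi)|^2\,d\xi\ll(\omega\times\omega)\{|x-y|\leq r\},
\end{equation}
and the two sides are comparable when $\xi_0=0$. This is a standard consequence of Plancherel's theorem.

\section{Proof of the results}

\subsection{Comparison with independent digits}
An \emph{$N$-block} is an interval of integers $(a,a+N]\subset(0,T]$ with $N\mid a$. Suppose that $qN\mid L$ and $0\leq j<q$. Given an $L$-block $(c,c+L]$, let $S_j(c)$ be the union of the $N$-blocks $(a,a+N]$ inside it with $a/N\equiv j\pmod q$. Thus $\#S_j(c)=L/q$.

\begin{defn}
A sequence of random words $W\in D^T$, with $T\to\infty$, is \emph{mixing} if there is $q\geq1$ such that for every $N$,
\begin{equation}\label{mixing}
\lim_{\substack{L\to\infty\\ qN\mid L}}\ \limsup_{T\to\infty}\ \frac1T\sum_{j}\sum_{c}\Big(\frac{sL}{q}-H(W_{S_j(c)}\mid W_{0,c})\Big)=0.
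\end{equation}
\end{defn}

Every term in this sum is non-negative. The condition allows $W$ to have much less entropy than the uniform word $V\in D^T$.

\begin{thm}\label{compare}
Let $W$ be mixing. For arbitrary maps $\varphi_1,\dots,\varphi_T:D\to\R^m$ and an arbitrary level $k$, all of which may depend on $T$,
\[
H_k\Big(\sum_i\varphi_i(W_i)\Big)\geq H_k\Big(\sum_i\varphi_i(V_i)\Big)-\big(sT-H(W)\big)-o(T).
\]
\end{thm}

We replace $V$ by $W$ one block at a time, as in Lindeberg's method. A block of $W$ depends on the letters just before it, so we first hide those letters with noise. A suitable choice of block lengths then lets us remove the noise at little cost.

\begin{proof}
Identify $D$ with the standard basis of $\Z^D$ and extend each $\varphi_i$ additively. For a sequence $A$ in $\Z^D$, write $\sm A_{a,b}=\sum_{a<i\leq b}\varphi_i(A_i)$. Fix $\epsilon>0$.

\smallskip\noindent\emph{The noise.}
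Let $E_1,E_2,\dots$ be independent and uniform on $\{0,\dots,B-1\}^D$. Take $G$ as in \eqref{hH}, with $G,W,V,E$ independent. Write
\[
E_i+W_i=E_i^*+\chi_i,
\]
where $E_i^*$ is the reduction modulo $B$. Then $E^*$ has the same law as $E$ and is independent of $W$. The carry $\chi_i$ takes at most $\#D+1$ values and is non-zero with probability $1/B$. Fix $B$ so large that this forces $H(\chi_i)\leq\epsilon$.

The same decomposition applies to any $D$-valued word $Y$. By \eqref{lip}, if $E_{a,b}$ is independent of $(Z,Y)$, then
\begin{equation}\label{absorb}
\big|h(Z+\sm Y_{a,b}+\sm E_{a,b})-h(Z+\sm E_{a,b})\big|\leq\epsilon(b-a).
\end{equation}

\smallskip\noindent\emph{The block lengths.}
Choose more than $(s/\epsilon+1)(H(E_1)/\epsilon+1)$ lengths, increasing so fast that any two of them, $N<L$, satisfy $qN\mid L$ and make the double sum in \eqref{mixing} at most $\epsilon T$ for large $T$. We may assume that they all divide $T$, since deleting boundedly many final letters changes each side of the theorem by $O(1)$.

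Put $X_a=G+\sm W_{0,a}$ and
\[
\Xi(N)=\sum_{N\text{-blocks }(a,b]}\partial\big(\sm V_{a,b}\mid X_a+\sm V_{b,T}\big)\in[0,sT].
\]
There is a family of more than $H(E_1)/\epsilon+1$ of our lengths on which $\Xi$ varies by at most $\epsilon T$. Let $Q$ be its largest member. For $0\leq a<T$ put $R_a=\sm V_{e,T}$, where $e$ is the least multiple of $Q$ exceeding $a$. Put
\[
\Gamma(N)=\sum_{N\text{-blocks }(a,b]}\partial\big(\sm E_{a,b}\mid X_a+R_a\big)\in[0,H(E_1)T].
\]
By the pigeonhole principle again, the family contains $N<L\leq Q$ with
\begin{equation}\label{pigeon}
|\Gamma(N)-\Gamma(L)|\leq\epsilon T,\qquad|\Xi(N)-\Xi(Q)|\leq\epsilon T.
\end{equation}

In the next three steps, $(a,b]$ is an $N$-block inside the $L$-block $(c,c+L]$. We write
\[
R=R_a=R_c,\qquad Z=X_a+R,\qquad P=\sm E_{c,a}.
\]
Brackets without subscripts refer to $(a,b]$, and $\sum_a$ runs over all $N$-blocks. The variables $Z,P,\sm V,\sm E$ are independent.

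\smallskip\noindent\emph{Step 1: inserting the noise.}
We have
\begin{align*}
\partial(P\mid Z+\sm W)&\leq I(P;Z+P,W_{a,b})=\partial(P\mid Z)+I(P;W_{a,b}\mid Z+P)\\
&\leq\partial(P\mid Z)+I(P,Z;W_{a,b})\leq\partial(P\mid Z)+I(W_{0,a};W_{a,b}).
\end{align*}
Also $\sum_aI(W_{0,a};W_{a,b})=\sum_aH(W_{a,b})-H(W)\leq sT-H(W)$. Rearranging and summing,
\begin{equation}\label{step1}
\sum_a\big(h(Z+\sm W)-h(Z)\big)\geq\sum_a\big(h(Z+P+\sm W)-h(Z+P)\big)-\big(sT-H(W)\big).
\end{equation}

\smallskip\noindent\emph{Step 2: replacing $W$ by $V$.}
The variable $Z+P$ is a function of $G$, $R$ and
\[
\mathcal G_a=(W_{0,c},E^*_{c,a},\chi_{c,a}).
\]
Put $d_a=sN-H(W_{a,b}\mid\mathcal G_a)$. For each $c$ and $j$,
\begin{align*}
\sum_{(a,b]\subset S_j(c)}H(W_{a,b}\mid\mathcal G_a)&\geq H(W_{S_j(c)}\mid W_{0,c},E^*_{c,c+L},\chi_{c,c+L})\\
&\geq H(W_{S_j(c)}\mid W_{0,c})-\epsilon L.
\end{align*}
Hence $\sum_ad_a\leq(q+1)\epsilon T$.

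Apply Marton's inequality conditionally on $\mathcal G_a$, and independently of $(G,R)$. This couples $W_{a,b}$ with a uniform word $V'$ which is independent of $(G,R,\mathcal G_a)$ and differs from $W_{a,b}$ in $O(\sqrt{d_aN})$ letters on average. By \eqref{lip}, replacing $\sm W$ by $\sm{V'}$ changes $h(Z+P+\sm W)$ by at most $\sum_{a<i\leq b}H(W_i-V'_i)$.

Over all blocks, the expected proportion of differing letters is $O(\sqrt{(q+1)\epsilon})$. By concavity of entropy, the total change is at most $\epsilon'T$, where $\epsilon'$ depends only on $\epsilon,q,D,\lambda$ and tends to $0$ with $\epsilon$. Thus
\begin{equation}\label{step2}
\sum_a\big(h(Z+P+\sm W)-h(Z+P)\big)\geq\sum_a\partial(\sm V\mid Z+P)-\epsilon'T.
\end{equation}

\smallskip\noindent\emph{Step 3: removing the noise.}
By \eqref{submod} and \eqref{absorb},
\begin{align*}
\partial(\sm V\mid Z)-\partial(\sm V\mid Z+P)&=\partial(P\mid Z)-\partial(P\mid Z+\sm V)\\
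&\leq\partial(P\mid Z)-\partial(P\mid Z+\sm V+\sm E)\\
&\leq\partial(P\mid Z)-\partial(P\mid Z+\sm E)+2\epsilon N\\
&=\partial(\sm E\mid Z)-\partial(\sm E\mid Z+P)+2\epsilon N.
\end{align*}
The terms $\partial(\sm E\mid Z)$ sum to $\Gamma(N)$. By \eqref{absorb},
\[
\partial(\sm E\mid Z+P)\geq h(X_b+R+\sm E_{c,b})-h(X_a+R+\sm E_{c,a})-\epsilon N.
\]
Over one $L$-block the right side telescopes. Using \eqref{absorb} once more, its sum is
\[
h(X_{c+L}+R+\sm E_{c,c+L})-h(X_c+R)-\epsilon L\geq\partial(\sm E_{c,c+L}\mid X_c+R)-2\epsilon L.
\]
So $\sum_a\partial(\sm E\mid Z+P)\geq\Gamma(L)-2\epsilon T$, and \eqref{pigeon} gives
\begin{equation}\label{step3}
\sum_a\partial(\sm V\mid Z+P)\geq\sum_a\partial(\sm V\mid Z)-5\epsilon T\geq\Xi(N)-5\epsilon T.
\end{equation}
The last inequality is \eqref{submod}, since $\sm V_{b,T}$ is $R$ plus an independent variable.

\smallskip\noindent\emph{Conclusion.}
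Let $\Phi(a)=h(X_a+\sm V_{a,T})$. The left side of \eqref{step1} telescopes within each $Q$-block, and so equals
\[
\sum_{Q\text{-blocks }(a,b]}\big(h(X_b+\sm V_{b,T})-h(X_a+\sm V_{b,T})\big)=\Phi(T)-\Phi(0)+\Xi(Q).
\]
Combining \eqref{pigeon}--\eqref{step3}, we obtain
\[
\Phi(T)-\Phi(0)\geq-\big(sT-H(W)\big)-(6\epsilon+\epsilon')T.
\]
Since $\epsilon$ is arbitrary, \eqref{hH} completes the proof.
\end{proof}

\subsection{An upper estimate for all slices}
For a linear map $\tau:\R^n\to\R^d$, let
\[
\cN_k(\tau)=\max_x\#\{w\in D^k:|\tau z_w-x|\leq A\lambda^k\}.
\]
Changing the constant $A$ changes $\cN_k$ by a bounded factor. If $A$ is large in terms of a bound for $\|\tau\|$, then $\cN_{k+l}\leq\cN_k\cN_l$. So
\[
\phi(\tau)=\lim_k\tfrac1k\log\cN_k(\tau)=\inf_k\tfrac1k\log\cN_k(\tau).
\]
Each $\cN_k$ is upper semicontinuous in $\tau$. Consequently, if $\phi\leq\phi_0$ on a compact set of maps, then $\log\cN_k\leq\phi_0k+o(k)$ uniformly on that set.

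\begin{prop}\label{slices}
If $s>m$ and $\pi$ satisfies \eqref{A1}, then $\phi(\pi)\leq s-m$.
\end{prop}

\begin{proof}
We show by induction on $d\leq m$ that $\phi(\rho\pi)\leq s-d$ for all projections $\rho:\R^m\to\R^d$. The case $d=0$ is trivial. Suppose that the claim holds for $d-1$, and that $\tau=\rho\pi$ has
\[
\phi=\phi(\tau)=s-d+\kappa,\qquad\kappa>0.
\]
Note that $\kappa\leq1$ by the induction hypothesis.

\smallskip\noindent\emph{Step 1: a stationary process.}
Let $W$ be uniform on a set of words attaining $\cN_T(\tau)$. For $a+k\leq T$, the word $W_{0,a}$ determines $\tau z_{W_{a,a+k}}$ up to $O(\lambda^k)$. Hence
\[
H\big(W_{a,a+k}\mid[\tau z_{W_{a,a+k}}]_k\big)\geq H(W_{a,a+k}\mid W_{0,a})-O(1).
\]
The entropies on the right sum over $a$ to at least $k\phi T-O(k^2)$. The left side is a concave and continuous function of the law of $W_{a,a+k}$. Average the shifted laws over $a$ and take a weak limit as $T\to\infty$. We obtain a stationary process, denoted by $W$ from now on. With $U_a=\sum_{i\geq1}\lambda^i\tau W_{a+i}$, it satisfies
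\begin{equation}\label{fibre}
\phi k-O(1)\leq H(W_{0,k}\mid[U_0]_k)\leq\phi k+o(k),
\end{equation}
where the upper bound comes from the definition of $\phi$.

Let $h_0$ be the entropy rate of $W$ and let $\alpha=h_0-\phi$. We have $H(W_{0,k})=h_0k+o(k)$ and $H(W_{a,a+k}\mid W_{0,a})\geq h_0k$. Therefore, uniformly in $a$,
\begin{equation}\label{alpha}
\alpha k-o(k)\leq H_k(U_a\mid W_{0,a})\leq H_k(U_a)\leq\alpha k+o(k).
\end{equation}

\smallskip\noindent\emph{Step 2: saturation is rare.}
Let $\omega$ be the conditional law of $U_a$ given $W_{0,a}$, and let $j$ be uniform in $\{0,\dots,k-1\}$. We claim that
\begin{equation}\label{rare}
\mathbb P\big(\sat_{j,r}(\omega)>(1-\kappa/4)r\big)
\end{equation}
is arbitrarily small, uniformly in $a$, if $r$ is large and $k$ is large in terms of $r$.

Call a cube of level $r$ \emph{heavy} if $\tau z_w$ is within $A\lambda^r$ of it for at least $\lambda^{-(\phi-\kappa/2)r}$ words $w\in D^r$. By \eqref{fibre} and the definition of $\phi$, the cube $[U_0]_r$ is heavy with probability $1-o(1)$. Let $\rho':\R^d\to\R^{d-1}$ be any projection. By the induction hypothesis, the preimage under $\rho'$ of a cube of level $r$ meets at most
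\[
O\big(\cN_r(\rho'\tau)\lambda^{(\phi-\kappa/2)r}\big)\leq\lambda^{-(1-\kappa/2)r-o(r)}
\]
heavy cubes, uniformly in $\rho'$.

Now condition on a value of $W_{0,a}$. Under this conditioning put
\[
e_1=I\big(W_{a,a+j};[U_a]_{j+r}\mid[U_a]_j\big),\qquad e_2=\mathbb P\big([U_{a+j}]_r\text{ is not heavy}\big).
\]
Adding $W_{a,a+j}$ to the conditions in the definition of $\sat_{j,r}$ lowers the entropy by at most $e_1+O(1)$. Once this word is known, $U_a$ is a constant plus $\lambda^jU_{a+j}$. So
\[
\sat_{j,r}(\omega)\leq e_1+e_2r+(1-\kappa/2)r+o(r).
\]
The mean of $e_2$ is $o(1)$. For fixed $j$, the mean of $e_1$ is
\[
H_{j+r}(U_a\mid W_{0,a})-H_j(U_a\mid W_{0,a})-H_r(U_{a+j}\mid W_{0,a+j})+O(1).
\]
By telescoping and \eqref{alpha}, its average over $j$ is at most $\frac rkH_{k+r}(U_0)-\alpha r+o(r)$. This is $o(r)$ when $k$ is large in terms of $r$. As $e_1,e_2\geq0$, the claim follows from Markov's inequality.

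\smallskip\noindent\emph{Step 3: the words of a slice separate at a finer scale.}
Fix an integer $C_1\geq C+m+1$. For large $t$ put $\ell=C_1t$. Let $J=[\tau z_{W_{0,t}}]_t$, and write $\tau z_{W_{0,t}}=x_J+\lambda^tY$, where $x_J$ is the centre of $J$.

Consider the points $z_w$, $w\in D^t$, whose images under $\tau$ lie in a given ball of radius $O(\lambda^{t+\ell})$. We claim that they lie within $\lambda^t$ of an affine $(m-d)$-plane. Otherwise we can choose greedily $m-d+1$ of their differences, and then $d-1$ basis vectors, to get $v_1,\dots,v_m\in\Delta_t$ with $|v_1\wedge\dots\wedge v_m|\gg\lambda^{mt}$. Then $m-d+1$ of the bounded vectors $\pi v_i$ lie within $O(\lambda^{t+\ell})$ of the $(m-d)$-dimensional space $\ker\rho$. So $\det(\pi v_1,\dots,\pi v_m)=O(\lambda^{t+\ell})$, contrary to \eqref{A1}.

By \eqref{sep}, there are $O(\lambda^{-(m-d)t})$ such points. With \eqref{fibre} this gives
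\begin{equation}\label{fine}
H_\ell(Y\mid J)\geq\phi t-(m-d)t-O(1)=(s-m+\kappa)t-O(1).
\end{equation}

\smallskip\noindent\emph{Step 4: contradiction.}
Since $U_0=x_J+\lambda^t(Y+U_t)$, \eqref{alpha} gives
\begin{equation}\label{nogrowth}
H_\ell(Y+U_t\mid J)=H_{t+\ell}(U_0)-H_t(U_0)+O(1)=\alpha\ell+o(t).
\end{equation}
Fix a large $k$, and let $t\to\infty$ through multiples of $k$. For $i=0,k,\dots,\ell-k$, put $\mathcal F_i=(J,[Y]_i,W_{t,t+i})$. Let $Y_i$ be $\lambda^{-i}$ times the difference between $Y$ and the centre of $[Y]_i$. Let $\theta_i$ be the law of $Y_i$ given $\mathcal F_i$, and let $\omega_i$ be the law of $U_{t+i}$ given $W_{t,t+i}$.

As $\mathcal F_i$ determines $Y+U_t$ up to $O(\lambda^i)$, the chain rule gives
\[
H_\ell(Y+U_t\mid J)\geq\sum_i\Big(H_k\big(Y_i+\tau z_{W_{t+i,t+i+k}}\mid\mathcal F_i\big)-O(1)\Big).
\]
By stationarity,
\begin{equation}\label{indep}
\sum_iI(W_{0,t};W_{t+i,t+i+k}\mid W_{t,t+i})=I(W_{0,t};W_{t,t+\ell})=o(t).
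\end{equation}
In the $i$th term, resample $W_{t+i,t+i+k}$ from its law given $W_{t,t+i}$. By Pinsker's inequality, this changes the joint law by $o(1)$ in total variation, on average over $i$. Each entropy concerns a variable with $O_k(1)$ values. Hence
\begin{equation}\label{multi}
H_\ell(Y+U_t\mid J)\geq\sum_i\mathbb E\,H_k(\omega_i*\theta_i)-O(\ell/k)-o(t).
\end{equation}
Also, by \eqref{fine} and \eqref{indep}, for large $k$ and $t$,
\[
\sum_i\mathbb E\,H_k(\theta_i)\geq H_\ell(Y\mid J,W_{t,t+\ell})-O(\ell/k)\geq(s-m)t.
\]
Choose $i$ uniformly at random. Since $H_k(\theta_i)\leq dk+O(1)$, there is $c\in(0,\kappa/4)$, independent of $k$ and $t$, such that $H_k(\theta_i)\geq ck$ with probability at least $c$.

Take $\epsilon$ from Lemma \ref{growth}. Fix $r$ so large that the lemma applies and \eqref{rare} is below $\epsilon c/2$ for all large $k$. Let $\delta$ be the resulting constant. Both hypotheses of the lemma hold for $(\omega_i,\theta_i)$ with probability at least $c/2$. So \eqref{alpha}, \eqref{nogrowth} and \eqref{multi} yield, as $t\to\infty$,
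\[
\alpha k\geq\alpha k+c\delta k/2-o(k).
\]
This is false for large $k$.
\end{proof}

We need this estimate also when some digits are frozen. Fix $q$ with
\[
s'=s(1-1/q)>m.
\]
Given $N$ and $j$, consider the words of length $qN$ whose letters in $(jN,(j+1)N]$ are prescribed. They generate a homogeneous set of ratio $\lambda^{qN}$ and dimension $s'$, which inherits \eqref{sep} and \eqref{A1}. Changing the prescribed letters only translates the points $z_w$. Proposition \ref{slices} therefore gives, for fixed $N$ and $L\to\infty$ through multiples of $qN$,
\begin{equation}\label{frozen}
\#\{w\in D^L:w_{S_j(0)}=u,\ |\pi z_w-x|\leq A\lambda^L\}\leq\lambda^{-(s'-m)L-o(L)}.
\end{equation}
This is uniform in $u$, $x$ and $\pi\in\cA(C,\sigma)$.

\subsection{From mean square to uniform estimates: proof of Theorem \ref{density}}
All estimates in this subsection are uniform for $\pi\in\cA(C,\sigma)$.

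\smallskip\noindent\emph{Mean square estimates.}
Let $\nu_k^{(j)}$ be defined like $\nu_k$, but without the terms $i\equiv j\pmod q$. By \eqref{frozen} with $N=1$, it gives mass at most $\lambda^{mk-o(k)}$ to each ball of radius $\lambda^k$. Since $|\hat\nu_k|^{q-1}=\prod_j|\hat\nu_k^{(j)}|$, we have $|\hat\nu_k|^{2-2/q}\leq\sum_j|\hat\nu_k^{(j)}|^2$. So by \eqref{planch}, for every $\xi_0$,
\begin{equation}\label{ball}
\int_{|\xi-\xi_0|\leq\lambda^{-k}}|\hat\nu_k|^{2-2/q}\leq\lambda^{-o(k)}.
\end{equation}
Put $\beta=\sigma/(2qm)$ and $\gamma=\sigma/(9q)$. Covering by $O(\lambda^{-m\beta k})$ such balls and using \eqref{A2},
\begin{equation}\label{annulus}
\int_{\lambda^{-k/2}\leq|\xi|\leq\lambda^{-(1+\beta)k}}|\hat\nu_k|^2\ll\lambda^{\sigma k/q-m\beta k-o(k)}\ll\lambda^{3\gamma k}.
\end{equation}

We draw two consequences. First, the entropy of a probability vector $(p_i)$ is at least $-\log\sum p_i^2$. So \eqref{planch}, \eqref{ball} and \eqref{annulus} give
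\begin{equation}\label{spread}
H_{T+\ell}(\nu_T)\geq m(T+\ell)-o(T)\qquad(0\leq\ell\leq\beta T).
\end{equation}
Second, let $\psi\in C_c^\infty(\R^m)$ have integral zero. Then $\hat\psi(\lambda^k\xi)$ is $O(\lambda^{k/2})$ inside the inner boundary of the annulus in \eqref{annulus}, and decays rapidly beyond the outer one. Thus
\begin{equation}\label{L2}
\|\nu_k*\psi_k\|_2^2\ll_\psi\lambda^{3\gamma k}.
\end{equation}

\smallskip\noindent\emph{The uniform estimate.}
Put $u_k=\nu_k*\psi_k$. We claim that $\|u_k\|_\infty\to0$ exponentially fast.

The functions $u_\ell$ are supported in a fixed ball, and $\|u_\ell\|_\infty\leq\lambda^{-o(\ell)}$ by Proposition \ref{slices}. Apply Sobolev's inequality on each cube $J$ of level $\ell$, and \eqref{L2} to $\psi$ and its derivatives. This gives
\[
\sum_J\sup_J|u_\ell|^2\ll\lambda^{-m\ell+3\gamma\ell}.
\]
Hence the set $\mathcal B_\ell=\{|u_\ell|>\lambda^{\gamma\ell}\}$ meets $O(\lambda^{-(m-\gamma)\ell})$ cubes of level $\ell$.

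Suppose that the claim fails. Then along a sequence $k\to\infty$ there are maps $\pi\in\cA(C,\sigma)$ and points $x$ with $|u_k(x)|\geq\lambda^{o(k)}$. Write $k=T+\ell$ with $\ell=\lfloor\beta k/2\rfloor$, so that $T\ll\ell\leq\beta T$. By self-similarity,
\[
u_k(x)=\lambda^{(s-m)T}\sum_{w\in D^T}u_\ell\big(\lambda^{-T}(x-\pi z_w)\big).
\]
At most $\lambda^{-(s-m)T-o(T)}$ terms are non-zero. Let
\[
\mathcal W=\{w\in D^T:\lambda^{-T}(x-\pi z_w)\in\mathcal B_\ell\}.
\]
The words outside $\mathcal W$ contribute at most $\lambda^{\gamma\ell-o(T)}$, which is negligible. So a uniformly random word $W\in\mathcal W$ satisfies
\begin{equation}\label{bad}
H(W)\geq(s-m)T-o(T),\qquad H_{T+\ell}(\pi z_W)\leq(m-\gamma)\ell+O(1).
\end{equation}

We check that $W$ is mixing. Since $|\pi z_W-x|\ll\lambda^T$, the word $W_{0,c}$ determines $\pi z_{W_{c,c+L}}$ up to $O(\lambda^L)$. By \eqref{frozen},
\[
H(W_{S_j(c)}\mid W_{0,c})\geq H(W_{c,c+L}\mid W_{0,c})-(s'-m)L-o(L).
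\]
The entropies on the right sum over $c$ to at least $H(W)-sL$. As $s-s'=s/q$, the first part of \eqref{bad} gives \eqref{mixing}.

Now apply Theorem \ref{compare} with $\varphi_i=\lambda^i\pi$. Together with \eqref{spread} it gives
\[
H_{T+\ell}(\pi z_W)\geq m(T+\ell)-mT-o(T)=m\ell-o(T).
\]
This contradicts \eqref{bad} and proves the claim.

\smallskip\noindent\emph{The density.}
Let $f\in C_c^\infty(\R^m)$ have integral one. The measure $\nu$ is the convolution of $\nu_k$ with a copy of $\nu$ scaled by $\lambda^k$. So the claim with $\psi=f_1-f$ shows that $\|\nu*f_{k+1}-\nu*f_k\|_\infty\ll\lambda^{\eta k}$ for some $\eta>0$. Thus $\nu*f_k$ converges uniformly at this rate to a bounded density $g_\pi$ of $\nu$. The gradient of $\nu*f_k$ is $O(\lambda^{-k})$. Hence for all $k$,
\[
|g_\pi(x)-g_\pi(y)|\ll\lambda^{\eta k}+\lambda^{-k}|x-y|,
\]
and $g_\pi$ is H\"older continuous. Finally, $\nu_k*f_k-\nu*f_k=\nu_k*\psi_k$ with $\psi=f-\nu*f$, and the claim applies again.\qed

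\subsection{From linear maps to nonlinear maps}
Fix a closed ball $\Omega$ centred at $0$ with $\lambda(d+\Omega)\subset\Omega$ for all $d\in D$. It contains $K$ and every $z_w$. For $F:\Omega\to\R^m$ and $w\in D^k$, put
\[
F_w(z)=\lambda^{-k}F(z_w+\lambda^kz).
\]
The similarity $z\mapsto z_w+\lambda^kz$ takes zeros of $F_w$ in $K$ to zeros of $F$ in $K$. We write $F'$ for the derivative.

\begin{prop}\label{stable}
Let $\pi$ be admissible, let $0<b<s-m$, and let $U$ be a closed ball on which $g_\pi>0$. There are $\delta,C'>0$ with the following property. Suppose that $F$ is $C^1$, that $\|F'-\pi\|\leq\delta$ on $\Omega$, and that $-F(0)\in U$. Then $K\cap F^{-1}(0)$ carries a probability measure which gives mass at most $C'r^b$ to each ball of radius $r$. Each point of its support is a limit of points $z_w$ with $|w|\to\infty$ and $-F_w(0)\in U$.
\end{prop}

\begin{proof}
Let $U'$ be the concentric ball of half the radius. Apply Theorem \ref{density} with $f\geq0$ supported in $U'$. For all large $T$ and all $x\in U$, there are $\gg\lambda^{-(s-m)T}$ words $w\in D^T$ with $\lambda^{-T}(x-\pi z_w)\in U'$. Fix $T$ so that there are at least $\lambda^{-bT}$ of them. For $x=-F(0)$, each such word satisfies
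\[
-F_w(0)=\lambda^{-T}(x-\pi z_w)+O(\delta\lambda^{-T})\in U
\]
if $\delta$ is small. So $F_w$ satisfies the same hypotheses as $F$.

Iterating gives a tree of words in which each vertex has at least $\lambda^{-bT}$ children. On this tree $F(z_w)=O(\lambda^{|w|})$, so its branches converge to zeros of $F$ in $K$. Divide the mass of each vertex equally among its children. By \eqref{sep}, a ball of radius $\lambda^{jT}$ meets $O(1)$ of the sets $z_w+\lambda^{jT}K$ with $w\in D^{jT}$. This gives the required bound.
\end{proof}

\subsection{Proof of Theorem \ref{manifolds}}\label{sec:manifolds}
Near any of its points, $M$ is the zero set of an analytic submersion $F$ to $\R^m$. We work in a small compact coordinate ball $M_0\subset M$. Put $\pi_z=F'(z)$, so that $\ker\pi_z=T_zM$.

Since $M$ is connected, analytic and twisted, for each frame $\mathbf v$ the function $z\mapsto\det\pi_z\mathbf v$ vanishes on no open subset of $M_0$. So at each $(z,\mathbf v)$ it has a non-zero directional derivative of some order $j\geq0$, and this derivative stays bounded away from zero nearby. Finitely many such neighbourhoods cover all the pairs $(z,\mathbf v)$. Recall that if $j\geq1$ and $|f^{(j)}|\gg1$ on an interval, then $\{|f|\leq r\}$ is covered by $O(1)$ intervals of length $O(r^{1/j})$. Hence there is $e\geq1$ such that, uniformly in $\mathbf v$,
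\begin{equation}\label{sublevel}
\{z\in M_0:|\det\pi_z\mathbf v|\leq r\}
\end{equation}
has measure $O(r^{1/e})$. If $M$ is a curve, it is covered by $O(1)$ arcs of length $O(r^{1/e})$. By \eqref{nonconc}, $\pi_z$ is admissible for almost every $z$. Let $z_0$ be such a point in the interior of $M_0$, and put $\pi=\pi_{z_0}$.

For (1), take $M_0\subset M'$. The group $\pi\Z^n$ is dense in $\R^m$. Otherwise some $\xi\neq0$ has $\xi\cdot\pi\Z^n\subset\Z$, and then $|\hat\nu_k(p^k\xi)|=1$ for all $k$, contrary to \eqref{A2}. Choose a closed ball $U$ on which $g_\pi>0$, and let $U'$ be as above. By density, and by compactness of $\R^n/\Z^n$, there are $a_l\in\Z^n$ with
\[
|p^lz_0-a_l|=O(1),\qquad\pi(p^lz_0-a_l)\in U'.
\]
Define
\begin{equation}\label{Fl}
F^{[l]}(z)=p^lF\big(p^{-l}(a_l+z)\big).
\end{equation}
As $l\to\infty$, its derivative tends to $\pi$ uniformly on $\Omega$, and $-F^{[l]}(0)=\pi(p^lz_0-a_l)+o(1)$. So for each $b<s-m$, Proposition \ref{stable} applies to $F^{[l]}$ for all large $l$. The map $z\mapsto p^{-l}(a_l+z)$ takes its zeros in $K$ into $M_0\cap K_{p,D,l}$. The mass distribution principle gives (1).

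For (2), take a large $T$ and let $M'$ be the part of $M$ in a ball about $z_0$ on which $\|F'-\pi\|\leq p^{-T}$. Then $|\pi(z-z')|\leq p^{-T}|z-z'|$ for $z,z'\in M'$. A set $p^{-j}(a+K)$ is the union of the pieces $p^{-j}(a+z_w+p^{-T}K)$, $w\in D^T$. If the pieces of $w$ and $w'$ both meet $M'$, then $|\pi(z_w-z_{w'})|\ll p^{-T}$. By Proposition \ref{slices}, at most $p^{(s-m+\epsilon)T}$ pieces meet $M'$. Iterating proves (2).\qed

\subsection{Proof of Theorem \ref{curves}}
Here $m=n-1$. Suppose first that $s>m$, and let $0<b<1$. Apply Theorem \ref{abundant} with $\alpha=b/e$, and use the covering of \eqref{sublevel}. For suitable $C$ and $\sigma$, the set
\[
\{z\in M_0:\pi_z\notin\cA(C,\sigma)\}
\]
is covered by arcs $I_i$ with $\sum_i|I_i|^b$ as small as we please.

In particular, the points where $\pi_z$ is not admissible form a set of dimension zero. The proof of Theorem \ref{manifolds}(2) applies at all other points. By countable stability, $\Haus(M\cap K_{p,D,l})\leq s-m$ for all $l$.

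For the lower bound, take $b=(s-m)/2\leq1/2$. Choose the arcs so that their concentric triples have total length less than that of $M_0$. Place mass $|I_i|^b$ at the centre of $I_i$. Lebesgue's differentiation theorem, applied to this finite measure, gives an interior point $z_0$ of $M_0$ outside all the triples such that
\[
\sum_{I_i\cap B(z_0,r)\neq\emptyset}|I_i|^b\ll r.
\]
Use this $z_0$ in \eqref{Fl}. For large $l$, Proposition \ref{stable} gives a probability measure on $M\cap K_{p,D,l}$, supported within $O(p^{-l})$ of $z_0$, which gives each arc $I$ mass $O(p^{lb}|I|^b)$. The arcs $I_i$ have total mass $O(p^{lb-l})<1$. So the support contains a point $z_1$ with $\pi_{z_1}\in\cA(C,\sigma)$.

Since $\pi\mapsto g_\pi$ is continuous on $\cA(C,\sigma)$, the density $g_{\pi_{z_1}}$ is positive on the same ball $U$ once $l$ is large. Fix any such $l$. Along the branch leading to $z_1$, the maps $F^{[l]}_w$ satisfy $-F^{[l]}_w(0)\in U$, and their derivatives tend uniformly to $\pi_{z_1}$. So we can apply Proposition \ref{stable} to them, with $\pi_{z_1}$ and with any exponent below $s-m$. Hence $\Haus(M\cap K_{p,D,l})\geq s-m$.

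Finally, suppose that $s\leq m$. Write $K$ in base $p^u$ for a large $u$, and add digits until the dimension lies in $(m,m+\epsilon)$. The upper bound already proved gives $\Haus(M\cap K_{p,D,l})\leq\epsilon$ for every $\epsilon>0$.\qed

\section{Admissible maps: proof of Theorem \ref{abundant}}

We use two families of frames.

For each $k$ and each linearly independent $m$-tuple in $\Delta_k$, take a frame with the same span, together with the number $r=\lambda^{C_1k}$, where $C_1>2sm/\alpha$. There are $O(\lambda^{-2smk})$ tuples, so $\sum r^\alpha<\infty$. The assumed inequalities for these frames give \eqref{A1} with $C$ depending on $c$.

We turn to \eqref{A2}. Since $s>m$, the set $K$ lies in no affine $m$-plane. So $D-D$ contains linearly independent vectors $v_0,\dots,v_m$. For $\xi\in\R^m$, put
\[
y=(\xi\cdot\pi v_0,\dots,\xi\cdot\pi v_m)\in\R^{m+1}.
\]
By \eqref{A1}, $|y|\asymp_c|\xi|$. Call an index $i$ \emph{active} for $y$ if $\lambda^iy$ is at distance at least $\lambda/4$ from $\Z^{m+1}$. In the product
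\[
|\hat\nu_k(\xi)|=\prod_{i=1}^k\Big|\frac1{\#D}\sum_{d\in D}\mathrm e(\lambda^i\xi\cdot\pi d)\Big|,
\]
where $\mathrm e$ is the standard character of $\R/\Z$, each active index contributes a factor at most $\varrho$. Here $\varrho<1$ depends only on $\lambda,D,m$.

Let $\mathcal E_j$ be the set of $y$ with $\lambda^{-j}\leq|y|<\lambda^{-j-1}$ which have at most $2\epsilon j$ active indices in $[1,j]$. Let $n_i$ be a nearest lattice point to $\lambda^iy$. There are $O(1)$ choices for $n_j$. Given $n_{i+1}$, there are $O(1)$ choices for $n_i$. There is only one choice if neither $i$ nor $i+1$ is active, because then $|n_i-\lambda^{-1}n_{i+1}|<1/2$. Counting also the possible sets of active indices, we can fix $\epsilon>0$ so small that $\mathcal E_j$ is covered by $O(\lambda^{-\alpha j/4})$ balls of radius $O(1)$ with centres in $\mathcal E_j$.

For each centre $y^*$, take a frame $\mathbf v$ spanning the $m$-plane
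\[
R=\Big\{\sum_ia_iv_i:a\cdot y^*=0\Big\},
\]
together with the number $r=\lambda^{j/2}$. Again $\sum r^\alpha<\infty$.

Suppose that the vector $y$ associated with $\xi$ lies in the ball about $y^*$. Then $|\xi\cdot\pi v|=O(1)$ for unit vectors $v\in R$, while $|\xi|\gg_c\lambda^{-j}$. Hence $|\det\pi\mathbf v|\ll_c\lambda^j$. This contradicts $|\det\pi\mathbf v|\geq c\lambda^{j/2}$ once $j$ is large in terms of $c$.

So for all large $\xi$, the vector $y$ has more than $2\epsilon j$ active indices in $[1,j]$, where $\lambda^{-j}\asymp_c|\xi|$. If $\sigma\leq\epsilon$ and $|\xi|\leq\lambda^{-(1+\sigma)k}$, then $k\geq(1-\epsilon)j$ for large $j$. At least $\epsilon j$ of the active indices are then at most $k$, and $|\hat\nu_k(\xi)|\leq\varrho^{\epsilon j}$. This is \eqref{A2}, for a small $\sigma$ which does not depend on $c$.\qed

\section{Proofs of Theorems \ref{A}, \ref{B}, \ref{C}}

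\subsection{Theorem \ref{A}}
Apply Theorem \ref{curves} to $\{(t,\dots,t^k):0<t<1\}$, with $p=10$ and $D$ the $k$th power of the set of nine permitted digits. Then $s+1-k=1-k\log_{10}(10/9)$. Numbers with two expansions affect only countably many $t$.

\subsection{Theorem \ref{B}}
The set $K$ contains a homogeneous set of dimension above one, by the following standard argument (compare \cite{PS}). At scale $r$ there are at least $r^{-\Haus K+o(1)}$ disjoint cylinders of diameter comparable to $r$. Their ratios take $r^{-o(1)}$ values. Keep those with the most frequent ratio, and pass to the second iterate if this ratio is negative. We may therefore assume that $K$ is homogeneous.

Let $\pi_t(x,y)=x+ty$. For $t$ in a bounded interval and a unit vector $v$, the set $\{t:|\pi_tv|\leq r\}$ is an interval of length $O(r)$. Theorem \ref{abundant}, used with every $\alpha>0$, shows that $\pi_t$ is admissible outside a set of dimension zero. Theorem \ref{density} gives the statement about densities.

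If $\pi_t$ is admissible, then Proposition \ref{stable} applies to $F=\pi_{t'}-u$ for all $t'$ near $t$ and all $u\in U$. So $\pi_{t'}K$ contains an interval for all $t'$ in an open set which contains every admissible parameter.

\subsection{Theorem \ref{C}}
Suppose that $F$ is $C^1$ near $z\in K$ and that $F'(z)$ is admissible. Let $w$ be a long initial word of an expansion of $z$. Proposition \ref{stable} applies to $F_w-F_w(0)-u$ for every $u\in U$. Hence the image of $K$ under $F$ has non-empty interior.

Now use coordinates centred at the viewpoint, and let $F(z)=(z_1/z_n,\dots,z_{n-1}/z_n)$. The $r$-neighbourhood of any hyperplane has $\mu$-measure $O(r^{s-n+1})$. In particular, $K\cap\{|z_n|\geq c\}$ has positive measure for some $c>0$. On this set, $|\det F'(z)\mathbf v|$ is comparable to the distance from $z$ to the hyperplane spanned by $\mathbf v$. So \eqref{nonconc} holds for the image under $F'$ of the restriction of $\mu$, and $F'(z)$ is admissible for some $z\in K$. This proves the theorem.

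For $n=2$, the same argument applies to $F(z)=z_1z_2$ and to $F(z)=|z-a|^2$. In both cases $F'(z)v$ is an affine function of $z$ whose gradient has length at least one, for every unit vector $v$.

\section{Further discussions}

Several problems are not settled here.
\begin{itemize}
\item \emph{Explicit directions.} Condition \eqref{A2} asks for a positive proportion of digit changes in certain expansions. We cannot verify it for a map such as $x+\sqrt2y$. On a twisted manifold this causes no difficulty, because we can choose the point at which to magnify.
\item \emph{Manifolds of dimension at least two.} We have not removed the $\epsilon$ from Theorem \ref{manifolds}(1) for fixed $l$. The proof for curves uses that the non-admissible points have dimension zero.
\item \emph{Small sets.} When $\Haus K+1<n$, Theorem \ref{curves} gives dimension zero. The finiteness conjectured in \cite{Y} remains open.
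\item \emph{Different bases.} Theorem \ref{compare} makes no assumption on the maps $\varphi_i$, so it is not tied to one base. With multiplicatively independent bases, however, magnification moves the direction of a slice, and the proof of Proposition \ref{stable} no longer applies.
\end{itemize}

\end{document}
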